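\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{\sc Hamiltonian flows without fixed points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  We construct, on every connected non-compact symplectic manifold of dimension at least four, a complete time-independent Hamiltonian flow whose time-$1$ map has no fixed points.
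  This settles the symplectic version of a question of Bourgin for an arbitrary manifold and an arbitrary symplectic form.
  On standard open balls, ellipsoids, and polydiscs we can also avoid all periodic points and, from dimension eight on, all periodic trajectories.
\end{abstract}

\section{Introduction}
\label{sec:intro}

A homeomorphism of the open unit disc that preserves area and orientation has a fixed point.
Bourgin \cite{Bourgin} proved this in 1968 and asked what happens in higher dimensions, and Asimov \cite{Asimov} found volume preserving counterexamples.
Colvin and Morrison \cite{CM} took up the symplectic version of the question, which we state for general manifolds:
\begin{quotation}
  Let $(M,\omega)$ be a connected non-compact symplectic manifold of dimension $2n \geq 4$, for instance an open ball.
  Must every symplectomorphism of $M$ have a fixed point?
\end{quotation}

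Colvin and Morrison found a fixed point when $M$ is a cell and the symplectomorphism is sufficiently close to the identity in the fine $C^1$ topology.
Morrison \cite{Morrison} constructed symplectic flows on an open cell which show that some such hypothesis is needed.
But symplectic cells are not determined by their volume, so an example on one of them says nothing about the others.
We know of no earlier construction that applies to a symplectic form given in advance.

The closest result for general manifolds is due to Buhovsky, Humili\`ere, and Seyfaddini \cite{BHS}.
On every closed connected symplectic manifold of dimension at least four they construct a uniform limit of Hamiltonian diffeomorphisms with only one fixed point.
They do so by joining the critical points of a Morse function by a tree, perturbing the time-$1$ map so that the tree becomes invariant, and collapsing the tree.

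We show that the answer to the above question is negative for \emph{every} $(M,\omega)$, and that the counterexample can be the time-$1$ map of a complete time-independent Hamiltonian flow (see Theorem~\ref{thm:main}).
We assume nothing about the volume, the topology, or the ends of $M$.
When $M$ is a punctured closed manifold, this gives a short proof of the theorem of \cite{BHS} and shows that their conclusion can be achieved by a flow (see Corollary~\ref{cor:BHS}).
On the standard ball we obtain a time-$1$ map with no periodic points (see Theorem~\ref{thm:points}) and, if $n \geq 4$, a complete flow with no periodic trajectory on any energy level (see Theorem~\ref{thm:trajectories}).
By contrast, almost every compact energy level in $\R^{2n}$ carries a periodic trajectory \cite{HZ}.
So in this almost existence theorem compactness cannot be traded for completeness and finite volume, even on a ball.

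It is easy to get rid of the critical points of a function by pushing them to infinity along rays.
The difficulty is that the resulting flow is usually incomplete, and a Hamiltonian vector field does not stay Hamiltonian when it is rescaled.
Moreover, an arc on which the Hamiltonian increases by $1$ sweeps out symplectic area $1$ in unit time, however little room there is near infinity.
We find room for this area by replacing the arc with a tightly wound helix and corrugating the Hamiltonian along it.
The use of spirals to store area goes back to Gromov \cite[\S3.4.2]{Gromov}.

After the preliminaries of Section~\ref{sec:prelim}, we carry out this corrugation in Section~\ref{sec:helix}; see Proposition~\ref{prop:helix}.
In Section~\ref{sec:main} we iterate it to prove Theorem~\ref{thm:main}.
Section~\ref{sec:delay} concerns linear flows on $\C^n$.
There we use recurrence to make the flow complete on the complement of a thin set without creating periodic trajectories; see Proposition~\ref{prop:complete}.
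As in the method of Anosov and Katok \cite{AK}, the new flow is a limit of conjugates of the linear one.
In Section~\ref{sec:examples} we choose the thin set so that its complement is symplectomorphic to the original domain, by the excision theorems of Stratmann \cite{Stratmann} and of Karshon and Tang \cite{KT}.

All manifolds are without boundary, and all functions are smooth unless we say otherwise.

\section{Preliminaries}
\label{sec:prelim}

\subsection*{Flows}

For a function $H$ on $(M,\omega)$, we define $X_H$ by $\omega(X_H,\cdot) = dH$, and we write $\Phi_H^t$ for its flow.
A \emph{trajectory of $H$} is a trajectory of $X_H$.
The flow is \emph{complete} if all its maximal trajectories are defined on $\R$.
A maximal trajectory that is not defined for all positive times has no compact set containing its forward half, and similarly for negative times.

We call $H$ \emph{$T$-slow} if it has no non-constant periodic trajectory of period $\leq T$.
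By Yorke's estimate \cite{Yorke}, the periods of the non-constant periodic trajectories of a vector field that lie in a given compact set have a positive lower bound.

Fix $b>0$.
We call $H \colon M \to [0,b)$ \emph{exhausting} if $\{H \leq c\}$ is compact for every $c<b$.
The flow of such a function is complete.

\subsection*{Rays}

A \emph{ray} is a proper smooth embedding $\rho \colon [0,\infty) \to M$; we use the same letter for its image.
The next lemma extends a vector field along a ray to a Hamiltonian vector field, as in \cite[Lemma~6.1]{KT}.

\begin{lemma} \label{lem:retract}
  Let $\rho$ be a ray in $(M,\omega)$, let $U$ be a neighbourhood of $\rho$, and let $L \subset M$ be compact.
  Then there exists a symplectomorphism $g$ of $M$, compactly supported in $U$, such that $g(\rho) \subset \rho \setminus L$.
\end{lemma}

\begin{proof}
  Choose $a>0$ with $\rho([a,\infty)) \cap L = \emptyset$.
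  Extend $\rho$ slightly to negative parameters, and take coordinates $(s,y)$ on a thin tube in $U$ around $\rho([0,a])$ in which the extended ray is the $s$-axis.
  Let $\beta(s) \geq 0$ be compactly supported in the range of $s$ and positive on $[0,a]$.
  Set
  \[
    G(s,y) := \beta(s) \sum_i \omega_{(s,0)}(\partial_s,\partial_{y_i})\, y_i ,
  \]
  and multiply $G$ by a cut-off function of $y$ that equals $1$ near $y=0$.
  Along the axis, $X_G = \beta(s)\partial_s$.
  Take $g := \Phi_G^t$ for large $t$.
\end{proof}

Let $H$ be an exhausting Morse function.
A \emph{system of ascending rays} for $H$ is a family of pairwise disjoint rays $\rho_q$, one for each critical point $q$, such that $\rho_q(0)=q$ and $(H\circ\rho_q)'>0$ on $(0,\infty)$.
A ray of the system that meets $\{H \leq c\}$ starts in this set, so each compact set meets only finitely many of the rays.

\begin{lemma} \label{lem:start}
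  Let $(M,\omega)$ be connected and non-compact, of dimension $\geq 4$.
  For arbitrarily small $b>0$ there exists a $2$-slow exhausting Morse function $H \colon M \to [0,b)$ that has a system of ascending rays.
\end{lemma}

\begin{proof}
  There is a proper Morse function $H_0 \colon M \to [0,\infty)$ without local maxima; see \cite{Phillips}.
  Fix a Riemannian metric.
  The points whose ascending gradient line converges to a critical point form a countable union of submanifolds of positive codimension.
  From every other point, the ascending gradient line goes to infinity.
  In a Morse chart at $q$ we have $H_0 = H_0(q)+|x|^2-|y|^2$, with at least one $x$-coordinate.
  Join $q$ by a straight segment to a point with $|x|>|y|$ whose gradient line goes to infinity, continue along that line, and smooth the corner.
  This gives a ray $\rho_q$ with $(H_0 \circ \rho_q)'>0$ on $(0,\infty)$.
  The level sets have dimension $\geq 3$, so by transversality we can perturb each ray in turn, within the level sets, to miss the previous ones.

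  Let $H := f \circ H_0$, where $f \colon [0,\infty) \to [0,b)$ is a diffeomorphism.
  This divides the periods on $\{H_0=c\}$ by $f'(c)$.
  By Yorke's estimate, $H$ is $2$-slow if $f'$ is small enough on each interval $[j,j+1]$.
  We may also make $b=\int_0^\infty f'$ as small as we like.
\end{proof}

\section{Slowing down along rays}
\label{sec:helix}

Suppose that our rays avoid a compact set $L$.
We would like everything that they sweep out in unit time to avoid $L$ too.
The proof that this can be arranged needs two directions that are tangent to the level sets and transverse to the flow, so it fails on surfaces.

\begin{proposition} \label{prop:helix}
  Let $(M,\omega)$ have dimension $2n \geq 4$, and let $1<T'<T$.
  Let $H \colon M \to [0,b)$ be a $T$-slow exhausting Morse function with a system of ascending rays, and let $L$ be a non-empty compact set that is disjoint from these rays.
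  Then there exist a $T'$-slow exhausting Morse function $H' \colon M \to [0,b)$, equal to $H$ near $L$, and a system of ascending rays for $H'$ that is disjoint from
  \[
    \bigcup_{|t| \leq 1} \Phi_{H'}^t(L).
  \]
\end{proposition}

\begin{proof}
  Let $m := \max_L H$.
  The set
  \[
    \Omega := \{x \mid \Phi_H^t(x) \notin L \text{ for all } |t| \leq 2\}
  \]
  is open and contains the critical points.
  We leave unchanged the rays $\rho_q$ with $H(q)>m$.
  We make the following construction near each of the finitely many other rays.

  \medskip\noindent\emph{The box.}
  Choose $H(q)<c_1<c_2<b$ such that $\rho_q \cap \{H \leq c_1\} \subset \Omega$ and $c_2>m$.
  Choose $d>0$ with $[c_1-2d,c_2+2d] \subset (H(q),b)$.
  Over this interval the ray is transverse to the level sets, whereas $X_H$ is non-zero and tangent to them.
  So around this part of the ray there is an embedded box $B$ with coordinates
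  \[
    (\tau,c,w) \in [-r,r] \times [c_1-2d,c_2+2d] \times \{w \in \R^{2n-2} \mid |w| \leq 2\}
  \]
  in which $H=c$, $X_H=\partial_\tau$, and the ray is $\{\tau=0,\ w=0\}$.
  These need not be Darboux coordinates.
  We take the boxes so thin that they are disjoint from each other, from $L$, and from the other rays, and that $B \cap \{c \leq c_1\} \subset \Omega$.

  Where $(w_1,w_2) \neq 0$, let $\theta \in \R/\Z$ be the argument of $w_1+iw_2$ divided by $2\pi$.
  Since $d\theta(X_H)=0$, the functions $H$ and $\theta$ Poisson commute.
  Consider the cylinder
  \[
    \Gamma := \{\tau=0,\ c_1 \leq c \leq c_2,\ w_1^2+w_2^2=1,\ w_3=\dots=w_{2n-2}=0\}.
  \]
  Let $\chi \colon M \to [0,1]$ be equal to $1$ near $\Gamma$ and be supported in the part of the interior of $B$ where $(w_1,w_2) \neq 0$ and $c_1-d<c<c_2+d$.

  \medskip\noindent\emph{The new Hamiltonian.}
  Choose $\eta \in (0,1)$ with $(1+\eta)T' \leq T$.
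  Choose $\delta \in (0,1)$ such that, in each box, $\chi=1$ near $\bigcup_{|t| \leq \delta}\Phi_H^t(\Gamma)$.
  Let $k \colon \R/\Z \to \R$ satisfy
  \[
    k(0)=0, \qquad k'(0)=1-\delta, \qquad -\eta \leq k' \leq 1-\delta .
  \]
  For $\eps>0$, define
  \[
    H_\eps := H - \eps\, \chi\, k(H/\eps-\theta)
  \]
  in each box, and $H_\eps := H$ elsewhere.
  With $k$ and $k'$ evaluated at $H/\eps-\theta$, we have
  \begin{equation} \label{eq:field}
    X_{H_\eps} = (1-\chi k')\,X_H + \eps\,(\chi k' X_\theta - k X_\chi),
    \qquad \delta \leq 1-\chi k' \leq 1+\eta .
  \end{equation}
  The second summand is $O(\eps)$ uniformly.
  So for small $\eps$ we have $d\tau(X_{H_\eps})>0$ on the boxes, and $H_\eps \colon M \to [0,b)$ is an exhausting Morse function with the same critical points as $H$.

  Fix a compact sublevel set of $H$ that contains the boxes in its interior; it is invariant under both flows.
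  Fix a Riemannian metric.
  For a trajectory $x(t)$ of $H_\eps$ in this set, let $\lambda(t) := \int_0^t (1-\chi k')(x(s))\,ds$.
  By \eqref{eq:field}, the curve $t \mapsto \Phi_H^{-\lambda(t)}(x(t))$ has speed $O(\eps)$ for $|t| \leq T$.
  Hence there is a constant $C$, independent of $\eps$ and of the trajectory, such that
  \begin{equation} \label{eq:shadow}
    \dist\big(x(t),\ \Phi_H^{\lambda(t)}(x(0))\big) \leq C\eps \qquad \text{for } |t| \leq T .
  \end{equation}

  \medskip\noindent\emph{Periods.}
  Suppose that $H_\eps$ has a non-constant trajectory $x(t)$ of period $P \leq T'$.
  It is not a trajectory of $H$, so we may assume that $x(0) \in \supp\chi$ for one of the boxes.
  Because $\tau$ increases along it in $B$, it must leave $B$.
  Because its speed is bounded independently of $\eps$, we get $P \geq P_0$ for a constant $P_0>0$.
  So $\lambda(P) \in [\delta P_0,T]$.
  As $H$ is $T$-slow, $\dist(y,\Phi_H^\lambda(y))$ has a positive lower bound for $(y,\lambda) \in \supp\chi \times [\delta P_0,T]$.
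  For small $\eps$, this contradicts \eqref{eq:shadow} at $t=P$.
  So $H_\eps$ is $T'$-slow.

  \medskip\noindent\emph{The new rays.}
  Inside $B$, replace the ray by the helix
  \[
    \tau=0, \qquad w=\beta(c)\big(\cos(2\pi c/\eps),\ \sin(2\pi c/\eps),\ 0,\dots,0\big),
  \]
  where $0 \leq \beta \leq 1$, $\beta=1$ on $[c_1-d,c_2+d]$, and $\beta=0$ near $c_1-2d$ and $c_2+2d$.
  At each point of the helix, either $\chi=0$ or $H/\eps-\theta=0$ in $\R/\Z$.
  So $H_\eps=H$ along the helix, and we obtain a system of ascending rays for $H_\eps$.
  Let $y$ lie on one of these rays.
  We claim that, for $\eps$ small enough independently of $y$, we have $\Phi_{H_\eps}^t(y) \notin L$ for $|t| \leq 1$.
  \begin{itemize}
    \item
      Suppose that the ray is unchanged, or that $H(y) \geq c_2$.
      Then $H_\eps(y)>m$, and the claim follows from conservation of $H_\eps$.
    \item
      Suppose that $H(y) \leq c_1$.
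      Then $y$ lies in $(\rho_q \cup B) \cap \{H \leq c_1\}$, a compact subset of $\Omega$ that does not depend on $\eps$.
      The claim follows from \eqref{eq:shadow}, because $|\lambda(t)| \leq 2$.
    \item
      Suppose that $c_1 \leq H(y) \leq c_2$, so that $y \in \Gamma$.
      In the interior of $\{\chi=1\}$, the function $H_\eps$ depends only on the commuting functions $H$ and $\theta$, so its flow preserves both.
      As long as the trajectory of $y$ stays there, it therefore satisfies $H/\eps-\theta=0$, and its velocity is $\delta X_H+\eps(1-\delta)X_\theta$.
      By the choice of $\delta$, for small $\eps$ it stays there for all $|t| \leq 1$.
      In particular, it stays in $B$.
  \end{itemize}
  Take $H' := H_\eps$.
\end{proof}

\section{Flows without fixed points}
\label{sec:main}

We now alternate between pushing the rays outwards and slowing down along them.

\begin{theorem} \label{thm:main}
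  Let $(M,\omega)$ be a connected non-compact symplectic manifold of dimension at least four.
  Then there exists a function $F \colon M \to \R$ whose Hamiltonian flow is complete and such that $\Phi_F^t$ has no fixed points for $0<t \leq 1$.
  Moreover, $\sup|F|$ can be made arbitrarily small.
\end{theorem}

\begin{proof}
  Let $E_1 \subset E_2 \subset \dots$ be non-empty compact sets whose interiors cover $M$.
  We construct $(1+\frac1j)$-slow exhausting Morse functions $H_j \colon M \to [0,b)$ and compact sets $K_j$ such that $H_j$ has a system of ascending rays disjoint from $K_j$, and
  \begin{equation} \label{eq:induction}
    H_{j+1}=H_j \text{ near } K_j,
    \qquad
    K_{j+1} = \bigcup_{|t| \leq 1}\Phi_{H_{j+1}}^t(K_j \cup E_j).
  \end{equation}
  Take $H_1$ from Lemma~\ref{lem:start}, and $K_1 := \emptyset$.
  Given $H_j$ and $K_j$, let $L := K_j \cup E_j$.
  Finitely many rays meet $L$.
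  Apply Lemma~\ref{lem:retract} to each of them, in disjoint neighbourhoods that miss $K_j$ and the other rays.
  We get a compactly supported symplectomorphism $g$ that is the identity near $K_j$ and moves all the rays off $L$.
  The moved rays form a system of ascending rays for $H_j \circ g^{-1}$, and this function is again $(1+\frac1j)$-slow.
  Applying Proposition~\ref{prop:helix} to it and to $L$, we obtain $H_{j+1}$ and its rays.

  The sets $K_j$ increase and their interiors cover $M$.
  By \eqref{eq:induction}, there is a smooth function $F \colon M \to [0,b)$ that, for each $j$, coincides with $H_j$ near $K_j$.
  It has no critical points, because $H_j$ has none in $K_j$.
  A periodic trajectory of $F$ lies in some $K_j$, so it is a trajectory of $H_j$, and its period is greater than $1$.
  Finally, let $x \in K_j$.
  For $|t| \leq 1$, the trajectory of $H_{j+1}$ through $x$ stays in $K_{j+1}$, so it is a trajectory of $F$.
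  Thus every trajectory of $F$ exists for $|t| \leq 1$, and the flow is complete.
\end{proof}

By Bourgin's theorem, the assumption on the dimension cannot be dropped.
Next we recover the theorem of Buhovsky, Humili\`ere, and Seyfaddini \cite{BHS}, with a flow in place of a single map.

\begin{corollary} \label{cor:BHS}
  Let $N$ be a closed connected symplectic manifold of dimension at least four, and let $p \in N$.
  Then there exists a continuous flow $\varphi^t$ on $N$, which is a smooth time-independent Hamiltonian flow on $N \setminus \{p\}$, such that each $\varphi^t$ is a uniform limit of Hamiltonian diffeomorphisms of $N$ and $p$ is the only fixed point of $\varphi^t$ for $0<t \leq 1$.
\end{corollary}

\begin{proof}
  Apply Theorem~\ref{thm:main} to $M := N \setminus \{p\}$.
  The complete flow of $F$ extends to a continuous flow $\varphi^t$ on the one-point compactification $N$ of $M$.
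  Fix $t$ and a small open ball $W$ around $p$, and let $K := (N \setminus W) \cup \varphi^{-t}(N \setminus W)$.
  Multiply $F$ by a compactly supported function on $M$ that equals $1$ near $\bigcup_{|s| \leq |t|}\varphi^s(K)$.
  The time-$t$ map of the product is a Hamiltonian diffeomorphism of $N$ that agrees with $\varphi^t$ on $K$.
  Both maps take $N \setminus K$ into $W$.
\end{proof}

\section{Delaying a linear flow}
\label{sec:delay}

The corrugation of Section~\ref{sec:helix} may create periodic trajectories of long period.
For a linear flow we can avoid this, because we can slow it down by a conjugation: a trajectory that lingers near a given set makes up for the lost time on its later visits.

Let $M \subset \C^n$ be a \emph{complete Reinhardt domain}, that is, a non-empty open set such that if $z \in M$ and $|z_i'| \leq |z_i|$ for all $i$ then $z' \in M$.
Balls, ellipsoids, and polydiscs are examples.
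Write $z_i=\sqrt{2a_i}\,e^{-\sqrt{-1}\,\theta_i}$, so that the standard form is $\omega=\sum d\theta_i \wedge da_i$.
The map $\mu := (a_1,\dots,a_n)$ takes $M$ properly onto a relatively open subset $\Delta$ of $[0,\infty)^n$.
Fix a continuous proper function $\zeta \colon M \to [0,\infty)$ that depends only on $\mu$.

For the rest of the paper, let
\[
  H := \sum_{i=1}^n \alpha_i a_i,
  \qquad
  (\alpha_1,\alpha_2,\alpha_3,\alpha_4,\dots) := (\sqrt2,-\sqrt3,\sqrt5,-\sqrt7,\dots),
\]
the square roots of the primes with alternating signs.
The only stationary point of $H$ is the origin.
Its other periodic trajectories are the circles in the coordinate axes $\C e_i$, with irrational minimal periods $2\pi/|\alpha_i|$.

\begin{definition} \label{def:admissible}
  A closed subset $Z$ of $M$ is \emph{admissible} if $\mu(Z)$ is a disjoint union $S_0 \sqcup \dots \sqcup S_r$, each $S_0 \cup \dots \cup S_l$ is closed in $\Delta$, $\mu^{-1}(S_0) \subset Z$, and for each $l \geq 1$ there is a set $I$ of at least two indices such that the following holds.
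  \begin{itemize}
    \item[(i)] On $S_l$, we have $a_i>0$ for all $i \in I$, and $\sum_{i \in I}\alpha_i a_i=0$.
    \item[(ii)] Every point of $\mu^{-1}(S_l)$ with $\theta_i=0$ for all $i \in I$ is in $Z$.
    \item[(iii)] Every point of $Z$ with $z_i \neq 0$ for all $i \in I$ has $\theta_i=0$ for all $i \in I$.
  \end{itemize}
\end{definition}

\begin{lemma} \label{lem:delay}
  Let $Z$ be admissible, $A$ a compact subset of one of the sets $S_l$, $U$ an open neighbourhood of $Z$, and $\eps>0$.
  Then there exists a compactly supported symplectomorphism $h$ of $M$ with the following properties.
  \begin{itemize}
    \item $h$ is the identity near $Z$, and $H \circ h=H$ outside $U$.
    \item $|\mu \circ h-\mu| \leq \eps$ and $|\zeta \circ h-\zeta| \leq \eps$.
    \item Every trajectory of $H \circ h$ that starts in $C := Z \cap \mu^{-1}(A)$ stays in $U$ for times in $[-1,1]$.
  \end{itemize}
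\end{lemma}

\begin{proof}
  If $l=0$, take the identity.
  Otherwise, renumber the coordinates so that $1 \in I$, and let $Q := \sum_{i \in I}\alpha_i a_i$.
  By (i)--(iii), the compact set $C$ consists of the points of $\mu^{-1}(A)$ with $\theta_i=0$ for all $i \in I$.
  It lies in $\{Q=0\}$, and it is invariant under the flow of $H-Q$.

  The set $\mathcal T := \{t \mid \Phi_Q^{t}(C) \cup \Phi_Q^{-t}(C) \subset U\}$ is open and symmetric.
  It contains an interval $[-\tau,\tau]$ with $\tau>0$, and it has infinite measure, by the recurrence of linear flows on tori.
  So there is an odd compactly supported function $\sigma \colon \R \to \R$, vanishing near $0$, such that
  \begin{equation} \label{eq:sigma}
    \sigma(\tau)=1, \qquad \sigma' \geq -\tfrac12, \qquad \supp\sigma' \subset \mathcal T .
  \end{equation}
  Choose $N$ with $\supp\sigma \subset (-N,N)$.

  \medskip\noindent\emph{Coordinates.}
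  Put $p := Q$, $\theta_1=\alpha_1 t$, and $\theta_i=\alpha_i t+\eta_i$ for $i \in I \setminus \{1\}$.
  Let $\xi$ stand for the variables $(\eta_i,a_i)_{i \in I \setminus \{1\}}$ and $(z_i)_{i \notin I}$.
  Then $\omega=dt \wedge dp+\omega'$, where $\omega'$ is the standard form in $\xi$.
  Let $A'$ be the image of $A$ under the projection that forgets $a_1$, and consider the box
  \[
    |t| \leq N, \qquad |p| \leq \delta, \qquad
    \xi \in \Xi := \{\, |\eta_i| \leq \delta,\ \dist((a_2,\dots,a_n),A') \leq \delta \,\}.
  \]
  The curve $t \mapsto (\alpha_i t)_{i \in I}$ in the torus is injective.
  So for small $\delta$ the box is embedded in $M$, and by (iii) it meets $Z$ only where $t=0$.
  As $\delta \to 0$, its slice at $t$ shrinks to $\Phi_Q^t(C)$.
  So we can fix $\delta$ such that, in addition,
  \begin{equation} \label{eq:slices}
    \text{the slices with } t \in \supp\sigma' \cup [-\tau,\tau] \text{ are contained in } U .
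  \end{equation}
  Let $u(\xi)$ be a function of the $\eta_i$ and of $a_2,\dots,a_n$, with values in $[0,1]$, that is supported in the interior of $\Xi$ and equals $1$ where $\eta=0$ and $(a_2,\dots,a_n) \in A'$.
  Its flow preserves $H-Q$.

  \medskip\noindent\emph{The symplectomorphism.}
  Let $k \colon \R \to \R$ be supported in $(-\delta,\delta)$, with $k(0)=0$, $k'(0)=1$, and $-1/\max\sigma'<k' \leq 1$.
  Then $1+s\,\sigma'(t)k'(P)>0$ for all $s \in [0,1]$ and all $t,P$.
  So the equations
  \begin{equation} \label{eq:generating}
    T=t+s\,\sigma(t)k'(P), \qquad p=P+s\,\sigma'(t)k(P)
  \end{equation}
  define diffeomorphisms $f_s \colon (t,p) \mapsto (T,P)$ of the plane, supported in $\supp\sigma \times \supp k$, with $f_0$ the identity.
  Indeed, for fixed $t$ the second equation is an increasing diffeomorphism $P \mapsto p$, and for fixed $P$ the first is an increasing diffeomorphism $t \mapsto T$.
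  Let $\kappa := \sigma(t)k(P)$, regarded as a function of $(t,p,s)$.
  By \eqref{eq:generating}, $d(tP+s\kappa)=p\,dt+T\,dP+\kappa\,ds$, so
  \[
    dT \wedge dP=dt \wedge dp+ds \wedge d\kappa .
  \]
  On the box, define
  \[
    h(t,p,\xi) := \big(f_{u(\xi)}(t,p),\ \Phi_u^{\kappa(t,p,u(\xi))}(\xi)\big).
  \]
  The second component pulls back $\omega'$ to $\omega'+d\kappa \wedge du$, so $h^*\omega=\omega$.
  Because $h$ preserves $u$, it is a bijection of the box.
  It is the identity near the boundary of the box and near $\{t=0\}$.
  So it extends to a symplectomorphism of $M$ that is the identity near $Z$.

  We have $H \circ h-H=P-p=-u\,\sigma'(t)k(P)$, and this vanishes outside $U$ by \eqref{eq:slices}.
  Both $P-p$ and $\kappa$ are bounded by a constant multiple of $\sup|k|$, and hence so is $\mu \circ h-\mu$.
  Replacing $k(P)$ by $\nu k(P/\nu)$ for small $\nu>0$, we obtain the second property.

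  Finally, let $x \in C$ and $|s| \leq 1$.
  Then $\Phi_H^s(x)$ has coordinates $(s,0,\xi)$ with $u(\xi)=1$.
  For such $\xi$ we have $h(t,0,\xi)=(t+\sigma(t),0,\xi)$.
  So
  \[
    \Phi_{H \circ h}^s(x)=h^{-1}(\Phi_H^s(x))=(t,0,\xi), \qquad \text{where } t+\sigma(t)=s .
  \]
  By \eqref{eq:sigma}, $|t|<\tau$.
  By \eqref{eq:slices}, this point is in $U$.
\end{proof}

\begin{proposition} \label{prop:complete}
  Let $Z \subset M$ be admissible.
  Then there exists a function $F \colon M \setminus Z \to \R$ whose Hamiltonian flow is complete and that has the following property.
  Near each compact subset of $M \setminus Z$, it equals $H \circ g$ for some symplectomorphism $g$ of $M$ that fixes $Z$ pointwise.
\end{proposition}

\begin{proof}
  We apply Lemma~\ref{lem:delay} to a sequence of triples $(A_j,U_j,\eps_j)$, chosen recursively, to obtain symplectomorphisms $h_j$.
  Write $g_j := h_j \circ \dots \circ h_1$ and $H_j := H \circ g_j$.
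  Let $V_j$ be the open set of points whose trajectory under $H \circ h_j$ stays in $U_j$ for times in $[-1,1]$.
  It contains $Z \cap \mu^{-1}(A_j)$.
  Since $\mu$ is proper, we can choose $r_j>0$ such that
  \[
    Z \cap \{\dist(\mu,A_j) \leq 2r_j\} \subset V_j .
  \]
  We take $U_1 := M$.
  We take $U_{j+1}$ within distance $1/j$ of $Z$, and so small that $g_j$ is the identity near its closure $\overline U_{j+1}$ in $M$ and that
  \begin{equation} \label{eq:nested}
    \overline U_{j+1} \subset U_j \cap \big(V_j \cup \{\dist(\mu,A_j)>2r_j\}\big).
  \end{equation}
  We take $\eps_j := 2^{-j}\min\{1,r_1,\dots,r_{j-1}\}$.

  We choose the sets $A_j$ in rounds.
  In round $m$ we go through $l=0,\dots,r$.
  For each $l$, we let $A_j$ be the set of points of $S_l \cap \mu(\{\zeta \leq m\})$ that are not in the open $r_i$-neighbourhood of any earlier set $A_i$ of this round, skipping the step if this set is empty.
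  These neighbourhoods cover the part of $S_0 \cup \dots \cup S_{l-1}$ in $\mu(\{\zeta \leq m\})$, and $S_0 \cup \dots \cup S_l$ is closed, so $A_j$ is compact.
  As a result,
  \begin{equation} \label{eq:often}
    \text{each } a \in \mu(Z) \text{ satisfies } \dist(a,A_j)<r_j \text{ for infinitely many } j .
  \end{equation}

  Outside $g_j^{-1}(U_{j+1})=U_{j+1}$, we have $H_{j+1}=H_j$.
  So there is a smooth function $F$ on $M \setminus Z$ that, for each $j$, equals $H_j$ outside $U_{j+1}$.
  It remains to show that its flow is complete.

  Suppose that $x \colon [0,t_*) \to M \setminus Z$ is a maximal forward trajectory of $F$ with $t_*<\infty$.
  Each compact piece of it is a trajectory of $H_j$ for all large $j$, and the flow of $H_j$ preserves $\mu \circ g_j$ and $\zeta \circ g_j$.
  Because $|\zeta \circ g_j-\zeta| \leq 1$, the trajectory stays in a compact subset of $M$.
  It does not stay in a compact subset of $M \setminus Z$, so it accumulates at a point of $Z$.
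  The maps $\mu \circ g_j$ converge uniformly to a continuous map $\mu_\infty$, which is constant along the trajectory and equals $\mu$ on $Z$.
  So its value $a$ along the trajectory is in $\mu(Z)$.

  For $j$ so large that $x(0) \notin \overline U_j$, let $t_j$ be the first time at which the trajectory meets $\overline U_j$.
  Then $t_j \leq t_{j+1}<t_*$ and $x(t_j) \notin U_j$.
  Suppose that $\dist(a,A_j)<r_j$, and let $y := x(t_{j+1})$.
  Since $g_j(y)=y$, we have $|\mu(y)-a| \leq \sum_{i>j}\eps_i \leq r_j$.
  By \eqref{eq:nested}, $y \in V_j$.
  On $U_j$ we have $H_j=H \circ h_j$, so the trajectory of $H_j$ through $y$ stays in $U_j$ for times in $[-1,1]$.
  But $x|_{[0,t_{j+1}]}$ is a trajectory of $H_j$.
  So $t_{j+1}-t_j>1$.
  By \eqref{eq:often}, this happens for infinitely many $j$, which contradicts $t_*<\infty$.
  Backward trajectories are treated in the same way.
\end{proof}

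\section{Flows without periodic trajectories}
\label{sec:examples}

To return from $M \setminus Z$ to $M$, we use the following theorem.
A vector field $Y$ on a submanifold $N$ is \emph{null} if $\omega(Y,\cdot)$ vanishes on $TN$.

\begin{theorem}[Karshon--Tang {\cite[Theorem~6.3]{KT}}] \label{thm:KT}
  Let $Z$ be a closed subset of a symplectic manifold $W$.
  Assume that $Z$ lies in an embedded submanifold $N$ carrying a null vector field whose time-$1$ flow is a diffeomorphism from $N \setminus Z$ onto $N$.
  Then $W \setminus Z$ is symplectomorphic to $W$.
\end{theorem}

We need it only for products of a ray with a manifold, which were first excised by Stratmann \cite{Stratmann}.

\begin{lemma} \label{lem:excise}
  Let $M$ be a complete Reinhardt domain, $v \in \C^n$ a non-zero vector, and $\Sigma \subset M$ an embedded submanifold on which $z_i=0$ whenever $v_i \neq 0$.
  Let
  \[
    N := M \cap (\Sigma+\R v) \qquad \text{and} \qquad Z := M \cap (\Sigma+[0,\infty)v).
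  \]
  If $W \subset M$ is an open set that contains $N$ and in which $Z$ is closed, then $W \setminus Z$ is symplectomorphic to $W$.
\end{lemma}

\begin{proof}
  The constant vector field $v$ is null on $N$, and the fibres of $N \to \Sigma$ are open intervals.
  The flow of a complete positive multiple of $v$ identifies $(N,Z)$ with $(\Sigma \times \R,\Sigma \times [0,\infty))$.
  Let $s$ be the coordinate on $\R$.
  Apply Theorem~\ref{thm:KT} to $\beta(s)(s+1)^2\partial_s$, where $\beta \geq 0$ equals $1$ for $s \geq 0$ and $0$ for $s \leq -\frac12$.
  The trajectories of this vector field exist for all negative times, and they reach infinity in time $\leq 1$ exactly when they start in $\{s \geq 0\}$.
\end{proof}

We use the vectors
\[
  v := |\alpha_1|^{-1/2}e_1+|\alpha_2|^{-1/2}e_2
  \qquad \text{and, if $n \geq 4$,} \qquad
  v' := |\alpha_3|^{-1/2}e_3+|\alpha_4|^{-1/2}e_4 .
\]
The function $H$ vanishes at both.

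\begin{theorem} \label{thm:points}
  Let $n \geq 2$, and let $M \subset \C^n$ be a complete Reinhardt domain with the standard symplectic form.
  Then $M$ carries a complete time-independent Hamiltonian flow whose time-$1$ map has no periodic points.
\end{theorem}

\begin{proof}
  The ray $R := M \cap [0,\infty)v$ is admissible, with $S_0=\{0\}$, $S_1=\mu(R \setminus \{0\})$, and $I=\{1,2\}$.
  Let $F$ be the function on $M \setminus R$ given by Proposition~\ref{prop:complete}.
  A periodic point of $\Phi_F^1$ has a compact trajectory.
  Near this trajectory $F=H \circ g$, and $g$ takes the point to a periodic point of $\Phi_H^1$ outside $R$.
  But the origin is the only periodic point of $\Phi_H^1$.
  By Lemma~\ref{lem:excise} with $\Sigma=\{0\}$, the manifold $M \setminus R$ is symplectomorphic to $M$.
\end{proof}

\begin{theorem} \label{thm:trajectories}
  Let $n \geq 4$, and let $M \subset \C^n$ be a complete Reinhardt domain with the standard symplectic form.
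  Then there exists a function on $M$, without critical points, whose Hamiltonian flow is complete and has no periodic trajectories.
\end{theorem}

\begin{proof}
  Let $Z := P_0 \cup P_1 \cup \dots \cup P_n$, where
  \[
    P_0 := M \cap \big([0,\infty)v+[0,\infty)v'\big),
    \qquad
    P_i := \begin{cases}
      M \cap (\C e_i+[0,\infty)v') & \text{if } i=1,2, \\
      M \cap (\C e_i+[0,\infty)v)  & \text{if } i \geq 3.
    \end{cases}
  \]
  This set is closed in $M$ and contains the parts in $M$ of all the coordinate axes.
  Let $S_0$ be the image of the axes under $\mu$, and let $S_1$, $S_2$, $S_3$ be the images of the points of $M$ of the following forms, with $s,s'>0$ and $w \in \C$.
  \begin{center}
    \begin{tabular}{|c|l|c|}
      \hline
      Set & Points & $I$ \\ \hline
      $S_1$ & $sv+we_i$, \ $i \geq 3$ & $\{1,2\}$ \\
      $S_2$ & $s'v'+we_i$, \ $i=1,2$ & $\{3,4\}$ \\
      $S_3$ & $sv+s'v'$ & $\{1,2,3,4\}$ \\ \hline
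    \end{tabular}
  \end{center}
  These sets are disjoint, their successive unions are closed, and (i) and (ii) of Definition~\ref{def:admissible} hold by construction.
  For (iii), note that a point of $Z$ with $z_1z_2 \neq 0$ lies in $P_0$ or in some $P_i$ with $i \geq 3$, so its coordinates $z_1,z_2$ are positive.
  Similarly, $z_3,z_4$ are positive at every point of $Z$ with $z_3z_4 \neq 0$.
  So $Z$ is admissible.

  Let $F$ be the function on $M \setminus Z$ given by Proposition~\ref{prop:complete}.
  A constant or periodic trajectory of $F$ would give a constant or periodic trajectory of $H$ outside $Z$, and there is none.

  It remains to show that $M \setminus Z$ is symplectomorphic to $M$.
  We apply Lemma~\ref{lem:excise} $n+2$ times, each time taking $W$ to be the complement of what has already been removed.
  First we remove $R$, with $\Sigma=\{0\}$ and the vector $v$.
  Then we remove $P_0 \setminus R$, with $\Sigma=M \cap (0,\infty)v'$ and the vector $v$.
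  Then, for $i=1,\dots,n$, we remove $P_i \setminus P_0$, with $\Sigma=M \cap (\C \setminus \{0\})e_i$ and with the vector $v'$ if $i \leq 2$ or $v$ if $i \geq 3$.
  At each step the removed set is closed in $W$, because $R$ and the $P_i$ are closed in $M$.
  Also $N \subset W$, because a point of $N$ and a previously removed point never have the same set of non-zero coordinates.
\end{proof}

\begin{remark}
  If $M$ is bounded, then the functions of Theorems~\ref{thm:points} and~\ref{thm:trajectories} are bounded, and almost all their trajectories are recurrent.
  We have not determined whether Theorem~\ref{thm:trajectories} holds for $n=2$ or $n=3$, nor whether periodic points can be avoided on every manifold in Theorem~\ref{thm:main}.
  Our proof of Theorem~\ref{thm:trajectories} needs $H$ to be indefinite on the orthogonal complement of each coordinate axis, and this forces $n \geq 4$.
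\end{remark}

\begin{thebibliography}{99}

\bibitem{AK}
D.~V. Anosov and A.~B. Katok,
\emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms},
Trans. Moscow Math. Soc. \textbf{23} (1970).

\bibitem{Asimov}
D. Asimov,
\emph{On volume-preserving homeomorphisms of the open $n$-disk},
Houston J. Math. \textbf{2} (1976).

\bibitem{Bourgin}
D.~G. Bourgin,
\emph{Homeomorphisms of the open disk},
Studia Math. \textbf{31} (1968).

\bibitem{BHS}
L. Buhovsky, V. Humili\`ere, and S. Seyfaddini,
\emph{A $C^0$ counterexample to the Arnold conjecture},
Invent. Math. \textbf{213} (2018).

\bibitem{CM}
M. Colvin and K. Morrison,
\emph{A symplectic fixed point theorem on open manifolds},
Proc. Amer. Math. Soc. \textbf{84} (1982).

\bibitem{Gromov}
M. Gromov,
\emph{Partial Differential Relations},
Springer, 1986.

\bibitem{HZ}
H. Hofer and E. Zehnder,
\emph{Symplectic Invariants and Hamiltonian Dynamics},
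Birkh\"auser, 1994.

\bibitem{KT}
Y. Karshon and X. Tang,
\emph{Symplectic excision},
arXiv:2101.03534.

\bibitem{Morrison}
K. Morrison,
\emph{Symplectic flows on the open ball},
J. Differential Equations \textbf{46} (1982).

\bibitem{Phillips}
A. Phillips,
\emph{Submersions of open manifolds},
Topology \textbf{6} (1967).

\bibitem{Stratmann}
B. Stratmann,
\emph{Removing parametrized rays symplectically},
J. Symplectic Geom. \textbf{20} (2022).

\bibitem{Yorke}
J.~A. Yorke,
\emph{Periods of periodic solutions and the Lipschitz constant},
Proc. Amer. Math. Soc. \textbf{22} (1969).

\end{thebibliography}

\end{document}
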